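\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\re}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\so}{\mathbb{S}^{1}}
\newcommand{\sw}{\mathbb{S}^{2}}
\newcommand{\st}{\mathbb{S}^{3}}
\newcommand{\si}{\Sigma}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\av}{av}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{definition}[theo]{Definition}

\begin{document}

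\title[Black hole lattices and electrostatic systems]{Black hole lattices and the topology of electrostatic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which compact orientable three-manifolds carry an electrostatic system bounded by horizons. Such a manifold is known to be a spherical space form with some balls removed. We prove that every space form, with every positive number of balls removed, does occur, already in vacuum. In particular there is a static metric with connected horizon on the Poincar\'e homology ball. We also obtain static versions of the six Lindquist-Wheeler lattices, and a positive Einstein metric on an integral homology four-sphere which is not simply connected. The proof is a degree argument along a path of Einstein-Weyl equations, and its main step is a non-collapsing theorem.
\end{abstract}

\maketitle

\section{Introduction}

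The horizons of a static space-time are minimal surfaces in its time slices, and so minimal surface theory restricts the topology of these slices. The purpose of this paper is to prove that, for compact slices, the known restrictions are the only ones.

Let $(M^3,g)$ be a Riemannian manifold, $V$ a function and $E$ a vector field on $M$. The metric $-V^2dt^2+g$, with electric field $E$, solves the Einstein-Maxwell equations with cosmological constant $\Lambda$ when
\begin{equation}\label{es}
\begin{gathered}
\hess_gV=V(\Ric_g-\Lambda g+2E^\flat\otimes E^\flat-|E|^2g),\\
\Delta_gV=(|E|^2-\Lambda)V,\qquad \diver_gE=0,\qquad \curl_g(VE)=0.
\end{gathered}
\end{equation}

\begin{definition}
A compact electrostatic system is a solution $(M,g,V,E)$ of \eqref{es} on a compact, connected, orientable $3$-manifold, with $V\geq0$ and $V^{-1}(0)=\partial M\neq\emptyset$. It is a vacuum system if $E\equiv0$.
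\end{definition}

The components of $\partial M$ are the \emph{horizons}. On each of them $|\nabla V|$ is a constant, the \emph{surface gravity}. A vacuum system always has $\Lambda>0$.

Ambrozio \cite{A} proved that a vacuum system has spherical horizons and finite fundamental group. Cruz, Lima and de Sousa \cite{CLS} studied the topology of charged systems, with a view to their classification. Rocha de Farias \cite{Fa} then showed that the manifold underlying any compact electrostatic system is a spherical space form with finitely many open balls removed. The classical models \cite[Section 3]{CLS} realize only three of these manifolds: the ball, $[0,1]\times\sw$, and $\mathbb{RP}^3$ minus a ball. Our main result is that all of them are realized.

\begin{thmA}
Let $M$ be a compact, connected, orientable $3$-manifold with non-empty boundary. The following are equivalent:
\begin{enumerate}
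\item $M$ carries a compact electrostatic system;
\item $M$ carries a vacuum system whose surface gravities are all equal;
\item $M$ is a spherical space form $\st/\Gamma$ with $N\geq1$ open balls removed.
\end{enumerate}
\end{thmA}

Our contribution is the implication $(3)\Rightarrow(2)$. The case $N=1$ bears on the cosmic no-hair conjecture of Boucher, Gibbons and Horowitz \cite{BGH}, in its current form the statement that de Sitter is the only simply connected vacuum system with connected horizon. We do not settle this conjecture. Theorem A shows that simple connectivity cannot be replaced in it by any hypothesis on homology, because the Poincar\'e sphere minus a ball has the homology of a point.

In 1957 Lindquist and Wheeler \cite{LW} proposed to model a closed universe by equal black holes placed at the vertices of a regular polytope. Time-symmetric initial data of this kind with $\Lambda>0$ were studied in \cite{DC}. We prove that each of the six lattices admits an exact static equilibrium.

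\begin{thmB}
Let $G\subset O(4)$ be the symmetry group of a regular polytope with $5$, $8$, $16$, $24$, $120$ or $600$ vertices on $\st$. Then the complement in $\st$ of small balls around the vertices carries a $G$-invariant vacuum system.
\end{thmB}

Equality of the surface gravities makes the associated Riemannian $4$-manifold smooth, and this gives the next result.

\begin{thmC}
If $M$ is as in item (3) of Theorem A, the closed $4$-manifold $\partial(M\times D^2)$ admits an Einstein metric of positive scalar curvature. In particular, the fundamental group of any spherical space form of dimension three is the fundamental group of a positive Einstein rational homology $4$-sphere. For the binary icosahedral group this is an integral homology sphere.
\end{thmC}

We now outline the proof. We work on the universal cover, with a finite symmetry group $G\supset\Gamma$ that permutes the horizons transitively. We add to the vacuum equations a perfect fluid, whose strength is a parameter $b\geq0$, chosen so that the $4$-manifold is Einstein-Weyl and has positive Ricci curvature. For large $b$, gluing gives a solution consisting of small Schwarzschild black holes in the Einstein static universe. We show that this is the only way in which solutions can degenerate, and a degree argument then produces a solution with $b=0$.

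The difficulty is to exclude collapse. Vacuum systems do collapse when the number of horizons tends to infinity \cite{O}, so the argument has to use the topology. If $G$ is of polyhedral type, we show that the collapsing circles would form a Hopf fibration. A Bochner formula makes the limit flat, and the Gauss-Bonnet theorem gives a contradiction. In the other cases $G$ contains reflections, and we use a Frankel property of their mirrors in the Fermat metric $V^{-2}g$.

Vacuum systems other than the classical ones were found only recently. After the numerical work \cite{DGSW}, LeFloch and Rozoy \cite{LR} and McCormick \cite{Mc} glued small black holes along an axis of de Sitter or Schwarzschild-de Sitter space. Ozuch \cite{O}, Li and Sun \cite{LS}, Broder and Lafuente \cite{BL}, and Chu and Stern \cite{CS} constructed positive Einstein metrics on connected sums of copies of $\sw\times\sw$. Ozuch observed that his metrics come from axisymmetric vacuum systems. This is the case $\Gamma=1$ of Theorem A, and cyclic groups are accessible through quotients of axisymmetric examples. If $\Gamma$ is not cyclic, then $M$ admits no circle action at all \cite{Ra}, so the two-dimensional reduction behind those examples is not available. Moreover, for fixed $\Gamma$ and $N$ the vacuum problem has no small parameter.

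Gluing followed by a degree argument is also the scheme of \cite{LS}, where the parameters are cone angles. Our degree is of the type used by White \cite{W} and Anderson \cite{An3}. Einstein-Weyl structures with large symmetry groups were studied in \cite{MPPS}. Other borrowed ideas are credited where they are used.

Section \ref{ew} introduces the groups and the equations, and contains the basic estimates. The non-collapsing theorem is proved in Section \ref{nc}. Section \ref{small} describes the solutions with large $b$, and Section \ref{deg} contains the degree argument and the proofs of Theorems A, B and C. A linear rigidity property of the Schwarzschild metric is proved in the Appendix.

\section{Einstein-Weyl systems}\label{ew}

\subsection{The symmetry groups}

Let $D_k\subset O(2)$ be generated by $z\mapsto e^{2\pi i/k}z$ and $z\mapsto\bar z$, and let $W_k=D_k\times D_k$ act on $\st\subset\mathbb{C}^2$. Recall that a group is \emph{metabelian} if its commutator subgroup is abelian.

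\begin{definition}
A finite group $G\subset O(4)$ and a point $p\in\st$ form an admissible pair in each of the following cases:
\begin{itemize}
\item[(I)] $G_p\cap SO(4)$ is not cyclic, and no subgroup of $G$ of index at most two is metabelian;
\item[(II)] $G=W_k$ with $k\geq3$, and $p=(1,0)$;
\item[(III)] $G$ is generated by $W_k$, $k\geq3$, and $(z_1,z_2)\mapsto(z_2,z_1)$, and $p=(1,0)$.
\end{itemize}
\end{definition}

In all cases the rotations in the stabilizer $G_p$ form a non-cyclic group. Hence $G_p$ fixes no nonzero vector of $T_p\st$ and commutes with no nonzero skew endomorphism of it.

\begin{prop}\label{groups}
Let $\Gamma\subset SO(4)$ be a finite group acting freely on $\st$, and let $N|\Gamma|\geq3$. After conjugating $\Gamma$ in $O(4)$, there is an admissible pair with $\Gamma\subset G$ and $|G\cdot p|=N|\Gamma|$.
\end{prop}

\begin{proof}
Up to conjugation $\Gamma\subset U(2)$, see \cite[\S4]{Sc}. Its image in $PU(2)=SO(3)$ is cyclic, dihedral or polyhedral.

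In the cyclic case $\Gamma$ is diagonal, and we take type (II) with $k=N|\Gamma|$. In the dihedral case we may assume that $\Gamma$ is generated by a diagonal subgroup of order $e=|\Gamma|/2$ and a map $(z_1,z_2)\mapsto(\alpha z_2,z_1)$. Squaring this map gives $\alpha^e=1$. We take type (III) with $k=Ne$.

In the polyhedral case we use unit quaternions, with $(z,q)\in\so\times\st$ acting by $x\mapsto zxq^{-1}$. The preimage of $\Gamma$ is $\{(z,q):q\in H,\ z^{2m}=\chi(q)\}$, for a binary polyhedral group $H$, a character $\chi$ of $H$ and an integer $m\geq1$. Conjugating $H$, we arrange that $\omega=e^{i\pi/3}$ belongs to $H$ and that $j$ normalizes $H$. Conjugation by $j$ inverts $\chi$, since the abelianization of $H$ either has order at most two or is generated by $\omega$. So $(\omega,\omega)$ and $(j,j)$ generate a dihedral group $D$ of order six, which fixes $p=1$ and normalizes $\Gamma$.

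Let $\zz_e\subset\so$ be the isotropy group of $[p]$ for the circle action on $\st/\Gamma$, and put $G=\Gamma\cdot\zz_{eN}\cdot D$. This is a finite group, and $G\cdot p$ consists of $N$ orbits of $\Gamma$. A subgroup of index at most two contains the squares of the elements of $\Gamma$. These generate a group whose image in $SO(3)$ contains $A_4$, and whose commutator subgroup therefore contains the quaternion group. Thus $(G,p)$ is of type (I).
\end{proof}

\subsection{The equations}

From now on we fix an admissible pair. Let $M$ be the complement in $\st$ of small open balls around the points of $G\cdot p$, and let $\si$ be the boundary sphere around $p$. Let $P$ be the closed $4$-manifold obtained from $M\times(\re/2\pi\zz)$ by collapsing the circles over $\partial M$. The group $O(2)\times G$ acts on $P$, and all tensors on $P$ are invariant under it unless we say otherwise.

Let $\xi=\partial_t$ generate the circle action. An invariant metric has the form $\fg=g+V^2dt^2$, where $V=|\xi|$, $\partial M$ is totally geodesic, and $|\nabla V|=1$ on $\partial M$. By a \emph{solution} we mean an invariant metric such that
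\begin{equation}\label{EW}
\Ric_\fg=\Lambda\fg+b\big(|\xi|^2\fg-\xi^\flat\otimes\xi^\flat\big)
\end{equation}
for constants $\Lambda$ and $b\geq0$. This is the Einstein-Weyl equation in the Gauduchon gauge. On $M$ it reads
\begin{equation}\label{EW3}
\hess_gV=V\big(\Ric_g-(\Lambda+bV^2)g\big),\qquad\Delta_gV=-\Lambda V.
\end{equation}
So a solution with $b=0$ is a vacuum system. The function $u=\log V$ satisfies
\begin{equation}\label{logV}
\Delta_\fg u=2\pi\delta_{\partial M}-\Lambda
\end{equation}
on $P$, where $\delta_{\partial M}$ is the area measure of $\partial M$. If $A=|\partial M|$, then $\Lambda|P|=2\pi A$. Hence $\Lambda>0$ and $\Ric_\fg>0$. In particular volumes in $P$ are doubling.

A constant multiple of a solution is a solution. Until the end of Section \ref{nc} we normalize $\diam(M,g)=1$. We write
\[
d=\dist(\cdot,\partial M),\qquad\tau=\max V,\qquad V_s=\max_{\{d\leq s\}}V.
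\]
The volume of the ball $B(x,r)\subset P$ is denoted $v(x,r)$, or $v(r)$ when $x$ is a fixed base point on $\si$. The average over $P$ is denoted $\av$. The positive constants $c$ and $C$ do not depend on the solution.

\subsection{General properties}

The bound on $\nabla u$ below follows Anderson \cite{An2}. Item ii) is a gradient comparison in the spirit of \cite{BM}.

\begin{lemma}\label{point}
Every solution has the following properties.
\begin{itemize}
\item[i)] $\Lambda\leq C$, $|\nabla V|\leq1$, $V\leq d$ and $|\nabla u|\leq C/d$.
\item[ii)] There is $\varepsilon>0$ such that, if $s\leq1$ and $V_s\leq\varepsilon s$, then $\diam\si\leq2\pi V_s$ and $A\leq CV_s^2$.
\item[iii)] $\max d\geq c$.
\end{itemize}
\end{lemma}

\begin{proof}
Myers' theorem bounds $\Lambda$. Put $w=|\nabla V|^2$ and $\mathcal L=\Delta_g-\langle\nabla u,\nabla\cdot\rangle$. By \eqref{EW3} and Bochner's formula,
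\[
\mathcal Lw=2|\hess_gV|^2+2bV^2w\geq0.
\]
So $w\leq1$ and $V\leq d$. The Hessian of $u$ on $P$ has the eigenvalue $|\nabla u|^2$ in the direction of $\xi$. Hence $\Delta_\fg|\nabla u|^2\geq2|\nabla u|^4$ away from $\partial M$, and the Cheng-Yau cutoff argument on $B(x,d(x))$ gives $|\nabla u|\leq C/d$.

For ii), consider $f=w+\frac14(V^2/V_s^2+V^4/V_s^4)$ on $\{d\leq s\}$. We have $f=1$ on $\partial M$, and $f\leq C\varepsilon^2+\frac12<1$ on $\{d=s\}$. Where $f>1$ we have $w>\frac12$, and so
\[
\mathcal Lf\geq\frac{V^2}{4V_s^2}\Big(\frac{4}{V_s^2}-6\Lambda\Big)>0.
\]
Therefore $f\leq1$. By \eqref{EW3} and the Gauss equation, $w=1-K_\si V^2+o(V^2)$ near $\si$. It follows that $K_\si\geq1/(4V_s^2)$, and ii) follows from the Bonnet-Myers and Gauss-Bonnet theorems.

Finally, if $\max d$ is small, so is $\tau$, and by ii) so is $\diam\si$. Then $M$ is covered by $|G\cdot p|$ sets of small diameter, which contradicts $\diam M=1$.
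\end{proof}

\begin{lemma}\label{green}
Every solution satisfies the following estimates.
\begin{itemize}
\item[i)] For $x\notin\partial M$,
\[
-CA\int_{d(x)}^2\frac{r\,dr}{v(x,r)}\leq u(x)-\av u\leq C\Lambda,\qquad
|\nabla u|(x)\leq CA\int_{d(x)}^2\frac{dr}{v(x,r)}.
\]
\item[ii)] Let $s\leq1\leq K$ and $\diam\si\leq Ks$. Then $A\leq C_Kv(r)/r^2$ for $s\leq r\leq2$. Moreover $V\leq C_KV_s$ on $\{d\leq Ks\}$, and $V\geq c_KV_s$ on $\{s/K\leq d\leq Ks\}$.
\item[iii)] $b\tau^2\leq C$, and $|\nabla^j\Rm_g|+|\nabla^{j+2}u|\leq C_jd^{-2-j}$ for all $j\geq0$. Also
\[
|\Rm_g|(x)\leq C\Big(d(x)^{-1}\sup_{B(x,d(x)/2)}|\nabla u|+\Lambda+b\tau^2\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $H_\sigma$ be the heat kernel of $P$. By \eqref{logV},
\[
u(x)-\av u=-2\pi\int_{\partial M}\int_0^\infty\big(H_\sigma(x,y)-|P|^{-1}\big)\,d\sigma\,dy.
\]
The Li-Yau estimates \cite{LY} give $H_\sigma+\sqrt\sigma\,|\nabla H_\sigma|\leq Ce^{-\dist(x,y)^2/5\sigma}/v(x,\sqrt\sigma)$ for $\sigma\leq1$. For $\sigma\geq1$ we have $|H_\sigma-|P|^{-1}|+|\nabla H_\sigma|\leq Ce^{-c\sigma}/|P|$. Integration gives i).

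Test \eqref{logV} against a cutoff function equal to $1$ on $\{d\leq r\}$ and to $0$ on $\{d\geq2r\}$. By Lemma \ref{point}, this gives $A\leq Cr^{-2}|\{d\leq2r\}|\leq C_Kv(r)/r^2$. Two points $x,y$ of $\{d\leq Ks\}\subset M$ are, up to the action of $G$, at distance at most $3Ks$. Suppose $d(x)\geq s/K$, and split the time integral at $\sigma=s^2$. Using $H_\sigma(y,\cdot)\geq0$ in the first part and the gradient bound in the second, we get
\[
u(y)-u(x)\leq C_KA\Big(\frac{s^2}{v(s)}+s\int_s^2\frac{dr}{v(r)}\Big)\leq C_K.
\]
Since there is a point with $d=cs$, this proves ii).

By ii) with $s=1$, there is a minimizing segment of length $c$, orthogonal to $\xi$, on which $V\geq c\tau$. The second variation of its length gives $b\tau^2\leq C$. The metric $h=V^2g$ satisfies
\[
\Ric_h=2\,du\otimes du+(2\Lambda+bV^2)g,\qquad\Delta_hu=-\Lambda V^{-2}.
\]
So on $B(x,d(x)/2)$ the metric $V(x)^{-2}h$ is uniformly equivalent to $g$ and has curvature at most $C/d(x)^2$. Lifting by the exponential map and using elliptic estimates in harmonic coordinates, we bound all derivatives. The last inequality follows from $\Ric_g=\hess_gu+du\otimes du+(\Lambda+bV^2)g$ and the interior estimate for $\hess_gu$.
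\end{proof}

\subsection{Limits}

We will consider sequences of solutions. We omit the index and pass to subsequences without comment. A \emph{scale} is a sequence $s\leq1$ with $\diam\si\leq Cs$. The \emph{limit at scale $s$} is the pointed Gromov-Hausdorff limit $Y$ of $(M,s^{-2}g)$, based on $\si$. Let $Y^\circ$ be the set where the limit of $d/s$ is positive. It is not empty, by Lemma \ref{point}.

If $V_s/s\to0$, then $Y\setminus Y^\circ$ is finite and $Y$ is also the limit of $(P,s^{-2}\fg)$. By a theorem of Deng \cite{De}, geodesics in a limit of manifolds with $\Ric\geq0$ do not branch. So, for $x\neq z$ in $Y$, the points reached from $x$ by minimizing geodesics through $z$ lie on a single geodesic.

\begin{lemma}\label{conn}
Either $Y^\circ$ is connected, or $V_s/s\to0$ and $Y$ is a one-dimensional manifold.
\end{lemma}

\begin{proof}
Suppose $Y^\circ$ is disconnected. If $V_s/s\to0$, then by the preceding remark each component lies on finitely many geodesics. So $Y$ is a graph, and it does not branch.

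Suppose instead that $V_s\geq cs$. By Lemma \ref{green}, $V/s$ converges to a function that is positive exactly on $Y^\circ$. Let $\chi$ be $0$ where $V\leq e^{-2J}s$, $1$ where $V\geq e^{-J}s$, and affine in $u$ in between. The flux of $\nabla V$ through any level set in $M$ is at most $A$, so
\[
\int_P|\nabla\chi|^2\leq\frac{2\pi A}{J}\leq\frac{Cv(s)}{Js^2}.
\]
Keep $\chi$ near one component of $Y^\circ$ and replace it by zero elsewhere. For large $J$, this function violates the Poincar\'e inequality on a ball of $P$ that meets two components.
\end{proof}

We use the equivariant theory of collapse with bounded curvature in the following form. Klein bottles do not appear, since they do not embed in $\st$.

\begin{theo}[Fukaya \cite{Fu}, Cheeger-Fukaya-Gromov \cite{CFG}]\label{cfg}
Consider metrics on domains of $\st$, invariant under a fixed finite group, which converge equivariantly to a space $Y^\circ$ with locally uniform bounds on the curvature and all its derivatives. For each compact invariant domain $B\subset Y^\circ$ there are invariant domains $U\subset\st$ and equivariant Gromov-Hausdorff approximations $\pi:U\to B$ with the following properties.
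\begin{enumerate}
\item If $\dim Y^\circ=3$, then $\pi$ is a diffeomorphism and the convergence is smooth.
\item If $\dim Y^\circ=2$, then $Y^\circ$ is a surface with isolated cone points. The map $\pi$ is a Seifert fibration and an almost Riemannian submersion. Its fibres have lengths comparable to a number $\ell\to0$, and they generate the local fundamental groups. On local covers the metrics and $\pi$ converge smoothly, and the deck groups converge to the flow of a nowhere vanishing Killing field $Z$.
\item If $\dim Y^\circ=1$, then $Y^\circ$ is a manifold, possibly with boundary, and the fibres over interior points are tori. A neighbourhood of an endpoint corresponds to an embedded normal tube, of radius bounded below, around a closed geodesic whose length tends to zero.
\end{enumerate}
\end{theo}

In case (2) the base is planar, because $\st$ contains no Klein bottle and no non-separating torus. By Lemma \ref{green} and doubling, the limit at scale $s$ has dimension three if and only if $v(s)\geq cV_ss^3$.

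\begin{lemma}\label{reg}
Let $s$ be a scale.
\begin{itemize}
\item[i)] If $v(s)\geq cs^4$, then $(P,s^{-2}\fg)$ converges smoothly and equivariantly. If moreover $s\to0$ and $\tau\leq Cs$, the limit is a Riemannian Schwarzschild metric.
\item[ii)] If $\tau/s\to0$ and $v(s)\geq c\tau s^3$, then $Y$ is a smooth complete orientable $3$-manifold of constant curvature $\geq0$, flat if $s\to0$. On $Y^\circ$ the convergence is smooth and $V/\tau$ tends to a positive constant.
\end{itemize}
\end{lemma}

\begin{proof}
i) The Ricci curvature is bounded. By \cite{An1} and elliptic regularity for \eqref{EW}, it suffices to show that every smooth complete blow-up limit is $\re^4$. Such a limit is Ricci-flat with Euclidean volume growth. If $\partial M$ escapes to infinity, the limit is flat by Lemma \ref{green}.

Otherwise the circle action passes to the limit, which is asymptotic to a cone $\re^4/\Gamma'$ with $\Gamma'$ acting freely on the sphere \cite{BKN,CN}. On the cone, $\xi$ lifts to a nonzero linear Killing field that is orthogonal to hypersurfaces. So it rotates a single complex coordinate $z_1$, and it does so with unit speed because $|\nabla V|=1$ on its zero set. The globally defined function $Ve^{it}$ therefore lifts to a multiple of $z_1$. Hence $\Gamma'$ preserves $z_1$, so it fixes a plane and is trivial. By the Bishop-Gromov theorem the limit is $\re^4$.

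If $s\to0$, the limit of $(M,s^{-2}g,V/s)$ is a complete static vacuum solution with $\Lambda=0$ and compact non-empty horizon. By Reiris' theorem \cite{Re}, any such solution is Schwarzschild, a flat boost, or of Myers/Korotkin-Nicolai type. The potential is unbounded in the last two cases, so $\tau\leq Cs$ excludes them.

ii) Here $Y^\circ$ is a connected $3$-manifold with finite complement. By Lemma \ref{point},
\[
\int_M|\nabla V|^2=\Lambda\int_MV^2\leq\tau A\leq C\tau^3=o(\tau^2s).
\]
So $V/\tau$ tends to a constant, which is positive by the volume bound. By \eqref{EW3}, $Y^\circ$ has constant curvature $\geq0$, equal to zero if $s\to0$. Its Riemannian volume is proportional to the limit of the measures of $P$, so it is doubling.

It remains to remove a point $z\in Y\setminus Y^\circ$. As geodesics do not branch, almost every point is joined to a given $x\in Y^\circ$ by a minimizing geodesic inside $Y^\circ$. So the three-dimensional Bishop-Gromov inequality holds with centre $x$, and by continuity with centre $z$. A tangent cone at $z$ is thus smooth and flat away from the vertex, and has constant positive volume ratio. Equality holds in the comparison $\Delta r\leq2/r$ for the distance to the vertex, so it is the cone over a closed orientable surface of curvature one. This surface is connected, again because geodesics do not branch. Therefore the tangent cone is $\re^3$. A punctured neighbourhood of $z$ is then simply connected, and its developing map extends to an isometry onto a ball.
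\end{proof}

\section{Non-collapsing}\label{nc}

This section is devoted to the following estimate.

\begin{theo}\label{noncoll}
There is $c=c(G,p)>0$ such that every solution with $b>0$ and $\diam M=1$ satisfies $|P|\geq c\tau$.
\end{theo}

We suppose that it fails along a sequence, so that the limit at scale $1$ has dimension one or two.

\subsection{Topological preliminaries}

\begin{lemma}\label{torus}
Suppose a finite group $H\subset O(4)$ preserves an embedded torus in $\st$ and each of its sides. Then $H$ is metabelian, and no element of order at least three fixes a point of the torus.
\end{lemma}

\begin{proof}
The group acts effectively on the torus, by isometries of some flat metric. By Alexander's theorem one side is a solid torus. The linear parts preserve the direction of its meridian, so they lie in $\zz_2\times\zz_2$. Both claims follow.
\end{proof}

\begin{lemma}\label{hopf}
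Suppose $G$ is not metabelian, and preserves a Seifert fibration of a compact connected domain $U\subset\st$. Then there are no exceptional fibres, and any two fibres have linking number $\pm1$. In particular $G\subset SO(4)$.
\end{lemma}

\begin{proof}
Each component of $\st\setminus U$ is a homology solid torus. Replace it by a solid torus in which the same slope bounds. We get a homology sphere, and linking numbers in $U$ do not change. Let $m_j\geq0$ be the multiplicities of the exceptional fibres and of the new cores. The first homology modulo the fibre is $(\bigoplus_j\zz/m_j\zz)/\langle(1,\dots,1)\rangle$. It vanishes, so the $m_j$ are pairwise coprime.

A value $m_j\neq1$ thus occurs only once. The corresponding boundary torus, or the boundary of a tube around the corresponding fibre, is then $G$-invariant together with its sides. This contradicts Lemma \ref{torus}. So the homology sphere is a circle bundle over $\sw$, with Euler number $\pm1$. An element of $G$ reversing the orientation would change the sign of the linking number.
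\end{proof}

The next lemma is a standard covering argument, compare \cite{NZ}.

\begin{lemma}\label{cover}
Let $\Omega\subset P$ be open and connected, and let $\widetilde\Omega$ be the cyclic cover defined by a class $\eta\in H^1(\Omega;\zz)$. Let $x,y$ be joined by a path of length at most $C$ whose $4\delta$-neighbourhood lies in $\Omega$. Suppose $\eta$ is nonzero on a loop of length $r\leq\delta$ based at $x$. Then a ball of radius $\delta$ in $\widetilde\Omega$ centred over $y$ has volume at least $c_\delta|P|/r$. If $r$ is small, $B(y,\delta)$ contains a loop of length at most $2\delta$ on which $|\eta|\geq c_\delta/r$.
\end{lemma}

\begin{proof}
A ball of radius $\delta$ centred over $x$ covers $B(x,\delta/2)$ at least $\delta/2r$ times. The Bishop-Gromov inequality, applied along the lifted path, gives the first claim. Hence some point of $B(y,\delta)$ has at least $c_\delta/r$ preimages in the ball over $y$. Join two extreme preimages through the centre.
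\end{proof}

\subsection{Pairs of type (I)}

\begin{proof}[Proof of Theorem \ref{noncoll} for type (I)]
Let $Y$ be the limit at scale $1$. It is not a circle, since tori separate $\st$. If it has dimension one, then $Y$ or $Y^\circ$ is an interval by Lemma \ref{conn}. A subgroup of index at most two acts trivially on it, and preserves a torus fibre and its sides. This contradicts Lemma \ref{torus}.

So $Y^\circ$ is a connected surface. Choose a compact connected invariant domain $B\subset Y^\circ$ such that no component of $Y^\circ\setminus B$ is relatively compact in $Y^\circ$, and let $\pi:U\to B$ be the fibration. Each component of $\st\setminus U$ contains a point where $d<\min_Ud$, and hence contains a horizon. So $G$ is transitive on the $q$ boundary curves of $B$. By Lemma \ref{torus}, $q\geq3$. Note that $|P|$ is comparable to $\tau\ell$.

We will find a flat $G$-invariant metric on $B$ for which each boundary curve has total geodesic curvature in $2\pi\zz$. This number is the same for all the curves, and $\chi(B)=2-q$. The Gauss-Bonnet theorem then shows that $q$ divides $2$, a contradiction.\\

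\noindent
{\bf Step 1: There is an almost parallel one-form on $P$.}\\

Let $\omega$ be the $2$-form of a smooth $G$-invariant probability measure with compact support in the interior of $B$. The form $\pi^*\omega$ is closed on $\st$ and uniformly bounded. It has a primitive that vanishes near the removed balls, so it is exact on $P$. Let $\theta$ be its coexact primitive on $P$. By uniqueness, $\theta$ is $O(2)$-invariant, so $\theta(\xi)=0$, and it is $G$-invariant up to sign. Bochner's formula gives
\[
\av\big(|\nabla\theta|^2+(\Lambda+bV^2)|\theta|^2\big)=\av|\pi^*\omega|^2\leq C.
\]
By Lemma \ref{hopf}, $\theta$ has integral $\pm1$ over every fibre in a fixed collar of $\partial U$. The mean of $|\theta|$ on this collar is therefore at least $c/\ell$, and $V\geq c\tau$ there. Hence
\begin{equation}\label{almostflat}
\Lambda+b\tau^2\leq C\ell^2,\qquad\av|\nabla\theta|^2\leq C,\qquad a:=\av|\theta|\geq c/\ell.
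\end{equation}
The Poincar\'e inequality gives $\av(|\theta|-a)^2\leq C$. By Lemma \ref{green}, the local covers of $U$ converge to flat manifolds. On them $\theta/a$ converges to a parallel unit form $\theta_\infty$, invariant under $Z$. The convergence is smooth near $\partial U$, where $\theta$ is harmonic.

The function $\theta_\infty(Z)$ is locally constant. If it vanishes, $\theta_\infty$ descends to a parallel unit form on $B$, and the limit metric of $B$ has the required properties. So we assume $\theta_\infty(Z)\neq0$. Integrating over a fibre we get $a\leq C/\ell$. The leaves of $\ker\theta_\infty$ are flat and transverse to $Z$, so they induce a flat $G$-invariant metric on $B$. This is the metric we use.\\

\noindent
{\bf Step 2: The horizons have diameter at most $C\ell^{3/2}$.}\\

Let $\mathcal E$ be a component of $M\setminus U$. Let $\Omega\subset P$ be the preimage of the union of $\mathcal E$ with a fixed collar disjoint from the support of $\pi^*\omega$. On $\Omega$ the form $\theta$ is harmonic. Its periods are integers, since the fibre generates $H_1(\mathcal E)$. So $\theta=d\varphi$ with $\varphi:\Omega\to\re/\zz$. As $|\theta|$ is subharmonic, the mean value inequality gives $|\theta|\leq C/\ell$ on $\Omega$, after shrinking the collar.

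Let $x\in\mathcal E$. Apply Lemma \ref{cover} to a fibre of $\partial U$ and a shortest path from $\partial U$ to $x$. For $r\leq\delta$, the ball of radius $r$ over $x$ in $\widetilde\Omega$ has volume at least $cr^4|P|/\ell$. It covers each point at most $1+Cr/\ell$ times, because $|\theta|\leq C/\ell$. Thus
\[
v(x,r)\geq\frac{c\,r^4|P|}{\ell+r},\qquad 0<r\leq2.
\]
Since $A\leq C\ell^2|P|$, Lemma \ref{green} gives $\av u-u\leq C\ell^2(\ell/d^2+1/d)$ on $\mathcal E$. Therefore $V\geq c\tau$ on $\mathcal E\cap\{d\geq\ell^{3/2}\}$. As $V\leq d$, we get $\tau\leq C\ell^{3/2}$, and Lemma \ref{point} gives the claim.\\

\noindent
{\bf Step 3: Some level set of $\varphi$ has small total curvature.}\\

We average over level sets, as in \cite{St}. By Step 2 and the bound on $|\theta|$, there is $c_0>0$ such that the level sets of $\varphi|_{\mathcal E}$ lie in $\mathcal E'=\mathcal E\cap\{d\geq c_0\ell\}$ for a set of values of measure at least $1/2$. By Lemma \ref{green} and \eqref{almostflat},
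\[
|\Rm_g|(x)\leq\frac{CA}{d(x)\,v(x,d(x))}+C\ell^2.
\]
Summing over dyadic shells in $d$, we obtain
\[
\int_{\mathcal E'}|\Rm_g|\,V\,dv_g\leq CA/\ell+C\ell^2|P|\leq C\ell|P|.
\]
The refined Kato inequality gives $\Delta_\fg|\theta|\geq\frac14|\nabla\theta|^2/|\theta|$ on $\Omega$, in the sense of distributions. Testing against a cutoff function and using \eqref{almostflat}, we get $\int_{\mathcal E}|\nabla\theta|^2|\theta|^{-1}V\,dv_g\leq C|P|$. The Gauss curvature $K$ of the level sets satisfies $|K|\leq|\Rm_g|+|\nabla\theta|^2/|\theta|^2$. Since $V\geq c\tau$ on $\mathcal E'$,
\[
\int_{\mathcal E'}|K||\theta|\,dv_g\leq C|P|/\tau\leq C\ell.
\]

By the coarea formula there is a regular level set $S\subset\mathcal E'$ with $\int_S|K|\leq C\ell$. Its closure is a compact surface whose boundary is a section of $\pi$ over a boundary curve of $B$. By the Gauss-Bonnet theorem, the total geodesic curvature of $\partial S$ is within $C\ell$ of $2\pi\zz$. It converges to the total geodesic curvature of that curve in the flat metric of Step 1. This finishes the proof.
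\end{proof}

\subsection{Pairs of types (II) and (III)}

Let $c_1$ and $c_2$ be the intersections of $M$ with the circles $\{z_2=0\}$ and $\{z_1=0\}$. Let $\rho_j\in W_k$ be the rotation by $2\pi/k$ that fixes $c_j$, and let $T\cong\zz_k\times\zz_k$ be generated by $\rho_1$ and $\rho_2$. A \emph{mirror} is the fixed set in $M$ of a reflection in $W_k$. Mirrors are totally geodesic. Two adjacent mirrors $\Pi,\Pi'$ through $c_j$ meet exactly along $c_j$, at the angle $\pi/k$.

\begin{lemma}\label{axis}
For each $q\in c_j\setminus\partial M$, either the injectivity radius at $q$ is at least $c\,d(q)$, or $c_j$ is a closed geodesic of length at most $d(q)/2$ with normal injectivity radius at least $c\,d(q)$. Consequently, if $x\in\Pi$ and $\dist(x,c_j)\leq c\,d(x)$, then
\[
\dist(x,\Pi')\geq c\,\dist(x,c_j).
\]
\end{lemma}

\begin{proof}
Take a sequence of counterexamples, rescale so that $d(q)=1$, and apply Theorem \ref{cfg} to the unit balls around $q$, with the action of $\rho_j$. They collapse. The differential of $\rho_j$ at $q$ is a rotation of order at least three. So it preserves only one line, its axis, and only one plane.

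If the fibre through $q$ were a torus, $\rho_j$ would preserve its sides, contradicting Lemma \ref{torus}. Hence $\rho_j$ preserves a short circle, which is either the fibre through $q$ or the core of a tube containing $q$, and it fixes a point of this circle. It then fixes the circle pointwise. So the circle is $c_j$, and it is the core of a tube of radius bounded below. This proves the first claim. The second follows because the mirrors are planes in normal coordinates, or in Fermi coordinates around $c_j$.
\end{proof}

Let $\bar g=V^{-2}g$ be the Fermat metric, which is complete on the interior of $M$. Its use in arguments of the following kind goes back to Galloway \cite{Ga}.

\begin{lemma}\label{frankel}
Suppose $b>0$, and let $f(x)=\dist_{\bar g}(x,\Pi')$ for $x\in\Pi\setminus\partial M$. Then for every $\lambda>0$, each component of $\{f<\lambda\}$ meets $c_j$.
\end{lemma}

\begin{proof}
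Put $\phi=1/V$. By \eqref{EW3} and the formulas for a conformal change,
\[
\Ric_{\bar g}+2\phi^{-1}\hess_{\bar g}\phi=bV^2g>0.
\]
A positive local minimum of $f$ would give a stable $\bar g$-geodesic $\gamma$ orthogonal to $\Pi$ and $\Pi'$. By symmetry, $\phi'=0$ at its ends. Let $e_1,e_2$ be a parallel orthonormal normal frame. The second variations in the directions $\phi e_1$ and $\phi e_2$ add up to
\[
\int_\gamma\big(2\phi'^2-\phi^2\Ric_{\bar g}(\gamma',\gamma')\big)=-\int_\gamma\phi^2\big(\Ric_{\bar g}(\gamma',\gamma')+2\phi''/\phi\big)<0.
\]
So $f$ has no positive local minimum.

Take a minimizing sequence $x_l$ for $f$ in a component of $\{f<\lambda\}$. If it converges in the interior, its limit lies on $c_j$. Otherwise it converges to a point of $\partial M\cap c_j$, and $\dist_g(x_l,c_j)/V(x_l)$ is bounded. Then $(M,\bar g,x_l)$ converges to hyperbolic space, and the mirrors converge to planes meeting along a line. In the limit, $f$ decreases along the perpendicular to this line. So for large $l$ the point $x_l$ is joined to $c_j$ inside $\{f<\lambda\}$.
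\end{proof}

\begin{proof}[Proof of Theorem \ref{noncoll} for types (II) and (III)]
Let $\mathcal C_1$ be the union of $c_1$ and the $k$ horizons that meet it. It is connected and $W_k$-invariant. Its diameter $s$ in $M$ is a scale.\\

\noindent
{\bf Step 1: $v(s)\geq cV_ss^3$.}\\

Otherwise the limit at scale $s$ has dimension at most two. By Lemma \ref{axis}, $c_1$ has no limit point in $Y^\circ$, and $c_2$ has at most one. So $\max_{c_1}d=o(s)$, which forces $\diam\si\geq cs$. By Lemma \ref{point}, $V_s\geq cs$, and by Lemma \ref{conn}, $Y^\circ$ is connected.

The group $T$ does not embed in $O(3)$, so it cannot act effectively on a compact planar surface or on an interval. Hence some element of $T\setminus\{1\}$ preserves every fibre of $\pi$. Let $j$ be such that its component in $\langle\rho_j\rangle$ is not trivial. A path from a point to its image then meets two adjacent mirrors through $c_j$. We thus find $x_0\in\Pi$ with
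\[
cs\leq d(x_0)\leq Cs,\qquad\dist(x_0,c_j)\geq cs,\qquad\dist(x_0,\Pi')=o(s).
\]
As $V\geq cs$ near $x_0$, we have $f(x_0)\to0$. By Lemma \ref{frankel}, $x_0$ is joined to $c_j$ by a path in $\Pi$ on which $f\to0$ uniformly. Since $V\leq d$, we have $\dist(x,\Pi')=o(d(x))$ on this path. But along it the ratio $\dist(x,c_j)/d(x)$ takes every value in some fixed interval $[0,c]$. This contradicts Lemma \ref{axis}.\\

If $s\geq c$, Step 1 and Lemma \ref{green} give $|P|\geq c\tau$. So $s\to0$. Let $Y$ now be the limit at scale $1$, in which $\mathcal C_1$ converges to a point. If $Y$ has dimension one, it is an interval.\\

\noindent
{\bf Step 2: Two observations.}\\

(a) \emph{If a circle in the interior of $M$ is invariant under a subgroup of $T$ of index at most two, then it is $c_2$.} Indeed, such a subgroup is abelian, not cyclic, and of order greater than four, so it cannot act effectively on a circle. The only nontrivial elements of $T$ with fixed points are the powers of $\rho_1$ and of $\rho_2$, and $c_1$ is a union of arcs.

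(b) \emph{Suppose $y$ is joined to $\mathcal C_1$ by a path of bounded length that stays at distance at least $5\delta$ from $c_2$, with $\delta$ fixed. Then two adjacent mirrors through $c_2$ come within distance $Cs$ of each other inside $B(y,\delta)$.} To see this, join a point $x\in\mathcal C_1$ to $\rho_2x$ by a segment. Its $k$ translates form a loop of length at most $ks$, whose winding number around $c_2$ is $\pm1$ modulo $k$. By Lemma \ref{cover}, $B(y,\delta)$ contains a loop of bounded length that winds at least $c/s$ times around $c_2$. This proves (b).\\

\noindent
{\bf Step 3: Type (II).}\\

Here $Y\setminus Y^\circ$ is a single point. If $\dim Y^\circ=2$, choose $B$ as for type (I). Every component of $\st\setminus U$ contains a horizon, and all horizons lie in the connected set $\mathcal C_1$, which misses $U$. So $B$ is a disc, and $T$ preserves a fibre. If $Y$ is an interval, one of its endpoints lies in $Y^\circ$, and the core of the corresponding tube is invariant under a subgroup of index at most two.

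In both cases (a) shows that $c_2$ stays at a definite distance from $\partial M$. Apply (b) to a point $y$ on a shortest path from $\mathcal C_1$ to $c_2$, at a small fixed distance $5\delta$ from $c_2$. The conclusion contradicts Lemma \ref{axis}.\\

\noindent
{\bf Step 4: Type (III).}\\

The commutator subgroup of $G$ contains $\rho_1\rho_2^{-1}$ and $(z_1,z_2)\mapsto(\bar z_1,\bar z_2)$, which do not commute. Since $G\not\subset SO(4)$, Lemma \ref{hopf} excludes dimension two. So $Y$ is an interval. Now $c_2$ is also a union of arcs, so by (a) no endpoint lies in $Y^\circ$. The endpoints are therefore the limits of $\mathcal C_1$ and of its image under the exchange of $z_1$ and $z_2$.

Apply (b) near the midpoint, where $V\geq c\tau$, and then exchange $z_1$ and $z_2$. We get adjacent mirrors $\Pi,\Pi'$ through $c_1$ and a point $x_0\in\Pi$ with $\dist(x_0,\mathcal C_1)\geq c$ and $f(x_0)\leq Cs/\tau$. By Lemma \ref{frankel}, there is a path in $\Pi$ from $x_0$ to $c_1$ along which
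\begin{equation}\label{thin}
f\leq Cs/\tau,\qquad\text{and hence}\qquad\dist(\cdot,\Pi')\leq Cs.
\end{equation}
Let $x$ be a point of this path at distance $s$ from $\mathcal C_1$. By Step 1, the metrics $s^{-2}g$ converge smoothly and equivariantly near $x$. Since $x$ stays away from $\Pi\cap\Pi'$, we have $\dist(x,\Pi')\geq cs$, and so $f(x)\geq cs/V_s$. Comparing with \eqref{thin}, we get $V_s\geq c\tau$. Thus $\tau\leq Cs$ and $v(s)\geq c\tau s^3$.

If $\tau\geq cs$, Lemma \ref{reg} shows that the limit at scale $s$ is Schwarzschild. This is impossible, because it has $k$ horizons. So $\tau/s\to0$, and the limit at scale $s$ is a non-compact flat manifold $\re^3/H$, in which $\rho_1$ has a compact non-empty fixed set.

Lift the reflections in $\Pi$ and $\Pi'$ to reflections in two planes through a line $L$. The translations in $H$ form a lattice of rank at most two. It contains a vector parallel to $L$ and is invariant under a rotation of order $k\geq3$ around $L$, so it has rank one. Hence $H$ is generated by a screw motion along $L$, which commutes with both reflections and so preserves both planes. The distance from a point of one mirror to the other mirror then tends to infinity with the point. This contradicts \eqref{thin}.
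\end{proof}

\section{Small black holes}\label{small}

From now on, unless we say otherwise, solutions are scaled so that
\begin{equation}\label{norm}
\Lambda+b\av V^2=2.
\end{equation}

\subsection{The model metrics}

Let $y$ be a stereographic coordinate around $p$, in which the unit round metric is $\psi^2|dy|^2$ with $\psi=(1+|y|^2/4)^{-1}$. Let $\chi$ be a fixed radial cutoff function, equal to one near $y=0$ and with small support. For small $\tau>0$, let $\psi_\tau$ interpolate between $1$ on $\{|y|\leq\tau\}$ and $\psi$ on $\{|y|\geq2\tau\}$. Put $\mu=\tau\chi/(8|y|)$ and
\[
\fg_\tau=(1+\mu)^4\psi_\tau^2|dy|^2+\tau^2\Big(\frac{1-\mu}{1+\mu}\Big)^2dt^2,\qquad|y|\geq\tau/8.
\]
We do this at every point of $G\cdot p$, and use $g_{\st}+\tau^2dt^2$ elsewhere. Near each horizon $\fg_\tau$ is the Schwarzschild metric of mass $\tau/4$. So $\fg_\tau$ defines a continuous family of smooth invariant metrics on $P$.

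Let $\varrho=\tau+d$. We denote by $\|h\|_{j,\gamma}$ the supremum of $\varrho(x)^\gamma$ times the scale-invariant $C^{j,\alpha}$ norm of $h$ on $B(x,c\varrho(x))$, where the circle is unwrapped away from the horizons. A metric is \emph{$\eta$-close} to $\fg_\tau$ if its pullback $\fg$ by some equivariant diffeomorphism satisfies $\|\fg-\fg_\tau\|_{3,0}\leq\eta$.

\begin{prop}\label{degen}
Every sequence of solutions with $b>0$ has a subsequence for which one of the following holds.
\begin{enumerate}
\item $b$ converges, and the metrics converge smoothly to a solution, modulo equivariant diffeomorphisms.
\item $b\to\infty$, and the metrics are $o(1)$-close to $\fg_{\tau}$ with $\tau=(2/b)^{1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Rescale so that $\diam M=1$, and let $\tau=\max V$. By Theorem \ref{noncoll}, $|P|\geq c\tau$. If $\tau\geq c$, Lemma \ref{reg} gives smooth convergence. The limit has $\Lambda>0$, so we can return to the normalization \eqref{norm}, and (1) holds.

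Suppose $\tau\to0$. Then $A\leq C\tau^2$ and $\Lambda\leq C\tau$. By Lemma \ref{green}, $\log\tau=\av u+o(1)$. By Lemma \ref{reg}, the limit $Y$ at scale $1$ is a closed manifold of constant curvature $\geq0$, and $V/\tau\to1$ on $Y^\circ$.\\

\noindent
{\bf Step 1: If $\tau\ll s\ll1$, the limit at scale $s$ is $\re^3$ and $V/\tau\to1$.}\\

For small fixed $r$, the limit of $v(r)/(\tau r^3)$ is close to $8\pi^2/3$. Fix a small $r_0$, and let $s_*$ be the least number such that $v(r)\geq\tau r^3$ on $[s_*,r_0]$. Then $s_*\to0$ and $v(s_*)=\tau s_*^3$. By Lemma \ref{green},
\begin{equation}\label{neck}
\av u-u\leq C_\delta\,\tau/d\qquad\text{on }\{d\geq\delta\max(s_*,\tau)\}.
\end{equation}
Let $s\geq s_*$ and $\tau\ll s\ll1$. By Lemma \ref{reg} the limit at scale $s$ is complete and flat. It has Euclidean volume growth, so it is $\re^3$. By \eqref{neck}, $V/\tau\to1$, and so $v(s)/(\tau s^3)\to8\pi^2/3$. This fails for $s=s_*$. Hence $s_*\leq C\tau$, and the claim follows.\\

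\noindent
{\bf Step 2: The limit at scale $\tau$ is Schwarzschild, and the horizons stay apart.}\\

We have $v(\tau)\geq c\tau^4$, so Lemma \ref{reg} gives the first claim. By \eqref{neck} the mass of the limit is $1/4$. In particular the least distance $s$ between two horizons satisfies $s\gg\tau$. Suppose $s\to0$. At scale $s$ the horizons give at least two points of $\re^3$. The subgroup of $G$ that permutes them has a fixed point. But each of them is the only fixed point of its own stabilizer, which is a contradiction. So $s\geq c$.\\

\noindent
{\bf Step 3: Conclusion.}\\

By Step 1, each dyadic annulus with $\tau\ll d\ll1$ around $\si$ has an equivariant chart in which the metric is nearly Euclidean and the radius is nearly $d$. Consecutive charts differ, up to a small error, by an orthogonal map, which we absorb in the next chart. So the charts patch together, and they match the Schwarzschild region and the outer region. In particular $M$ is equivariantly diffeomorphic to $Y$ minus balls. Hence $Y$ is simply connected, and it is a round sphere.

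The diffeomorphism extends over the balls, because an equivariant diffeomorphism of $\sw$ is equivariantly isotopic to an isometry. By de Rham's theorem \cite{dR}, smoothly conjugate orthogonal actions of a finite group on spheres are orthogonally conjugate. So, after scaling, $Y$ is equivariantly isometric to $\st$. The limit of $\si$ goes to a fixed point $\pm p$ of $G_p$, and composing with the antipodal map we may assume it is $p$. In this scale $\Lambda\to0$ and $b\tau^2\to2$, so \eqref{norm} holds up to a factor $1+o(1)$. This gives (2).
\end{proof}

\subsection{The linearized operator}

Let $\cD$ be the group of equivariant diffeomorphisms of $P$ that preserve $\{t=0\}$, preserve $\si$ with its orientation, and fix the poles on $\si$ of the rotations in $G_p$. It has finite index in the group of all equivariant diffeomorphisms. An isometry in $\cD$ is conformal on $\si$ and fixes at least three points, so it is the identity on $\si$, and then on $P$. Thus $\cD$ acts freely on invariant metrics, and these have no nonzero invariant Killing fields.

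Equations \eqref{EW} and \eqref{norm} say that $F(\fg,b)=0$, where
\[
F(\fg,b)=\Ric_\fg-(2-b\av|\xi|^2)\fg-b\big(|\xi|^2\fg-\xi^\flat\otimes\xi^\flat\big).
\]
Let $\delta=-\diver$ and $\beta=\delta+\frac12d\tr$. Since $\xi$ is a Killing field, $\beta_\fg F(\fg,b)=0$ for every invariant $\fg$. The adjoint $\beta^*=\delta^*+\frac12\fg\,\delta$ is injective on invariant forms, because its kernel consists of Killing fields. Given a smooth $\fg_0$, put
\[
\Phi(h,b)=F(\fg_0+h,b)+\beta^*_{\fg_0+h}\,\delta_{\fg_0}h.
\]
The two terms are $L^2$-orthogonal, so $\Phi=0$ if and only if $F=0$ and $\delta_{\fg_0}h=0$.

Let $L=L_{\fg_0,b}$ be the derivative of $\Phi$ in $h$ at $h=0$. Its principal symbol is
\[
h\mapsto\tfrac12\big(|\zeta|^2h+(\tr h)\,\zeta\otimes\zeta-h(\zeta,\zeta)\,\fg_0\big).
\]
The last two terms form a skew map, so $L$ is strongly elliptic, and $L+\lambda$ is invertible for large $\lambda$. If $L$ is invertible, its \emph{sign} is the Leray-Schauder index of $(L+\lambda)^{-1}L$. The sign is invariant under equivariant diffeomorphisms, and is constant along paths of invertible operators.

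\begin{lemma}\label{linear}
There is $\eta>0$ such that, for $\tau$ small, $b=2/\tau^2$ and $\|\fg-\fg_\tau\|_{3,0}\leq\eta$, the operator $L=L_{\fg,b}$ is invertible and $\|h\|_{2,1/2}\leq C\|Lh\|_{0,5/2}$.
\end{lemma}

\begin{proof}
As $L$ has index zero, it suffices to prove the estimate, and by perturbation we may take $\fg=\fg_\tau$. If it fails, the Schauder estimates give $\tau\to0$ and tensors $h$ with $\|Lh\|_{0,5/2}\to0$ and $\max\varrho^{1/2}|h|=1$. Let the maximum be attained at $x$. Rescaling by $\varrho(x)$, we obtain a nonzero limit $h$ in one of three situations.

If $\varrho(x)\leq C\tau$, then $h$ contradicts Proposition \ref{schw} of the Appendix.

If $\tau\ll\varrho(x)\ll1$, then $h$ solves a homogeneous second order elliptic system with constant coefficients on $\re^3\setminus\{0\}$, and $|h|\leq|y|^{-1/2}$. The singularity is removable, and $h=0$ by Liouville's theorem.

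If $\varrho(x)\geq c$, the singularities at $G\cdot p$ are removable in the same way. So $h$ is a smooth invariant solution of $Lh=0$ on the product of $\st$ with a circle. This product solves \eqref{EW} with $\Lambda=0$ and $bV^2=2$. Applying $\beta$ gives $\delta h=0$, and then $h$ solves the linearization of \eqref{EW3} and \eqref{norm}. Let $\nu$ and $\dot\Lambda$ be the variations of $u$ and $\Lambda$. Then $\Delta\nu=-\dot\Lambda$ and $\dot\Lambda=-4\av\nu$, so $\dot\Lambda=0$ and $\nu=0$. What remains of $h$ is a divergence-free infinitesimal Einstein deformation of $\st$, and it vanishes.
\end{proof}

\begin{prop}\label{start}
For every sufficiently large $b$ there is a solution. Moreover $L$ is invertible at all solutions with this value of $b$, and has the same sign at all of them.
\end{prop}

\begin{proof}
Let $\tau=(2/b)^{1/2}$ and $\fg_0=\fg_\tau$. The product metric solves \eqref{EW} and the Schwarzschild metric is Ricci-flat. Since $\mu=O(\tau/\varrho)$ and $\psi_\tau-1=O(\varrho^2)$, the error $F(\fg_\tau,b)$ is $O(\tau/\varrho)$, with the corresponding bounds on derivatives. So $\|\Phi(0,b)\|_{0,5/2}\leq C\tau$. On the ball $\|h\|_{2,1/2}\leq C\tau$, the nonlinear part of $\Phi$ has Lipschitz constant $O(\tau^{1/2})$. By Lemma \ref{linear} and the contraction principle, $\Phi$ has a zero, which is smooth by ellipticity.

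By Proposition \ref{degen}, every solution with large $b$ is $\eta$-close to $\fg_\tau$. By Lemma \ref{linear}, $L$ is invertible along the segment joining the two metrics. So its sign is that of $L_{\fg_\tau,b}$.
\end{proof}

\section{Existence of vacuum systems}\label{deg}

\subsection{The degree argument}

\begin{theo}\label{exist}
For every admissible pair there is a solution with $b=0$.
\end{theo}

\begin{proof}
Suppose not. Fix a large $b_1$ as in Proposition \ref{start}, and let $\mathcal Z$ be the set of solutions with $0<b\leq b_1$, modulo $\cD$. By Proposition \ref{degen}, $\mathcal Z$ is compact. We work with metrics of Sobolev class $H^m$ and diffeomorphisms of class $H^{m+1}$, for a large $m$. As $\cD$ acts freely, Ebin's slice theorem \cite{E} shows that the sets $\{\fg_0+h:\delta_{\fg_0}h=0,\ h\text{ small}\}$ are charts for the quotient by $\cD$. In such a chart, $\mathcal Z$ is the zero set of $\Phi$, a Fredholm map of index one.\\

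\noindent
{\bf Step 1: After a small perturbation, $\mathcal Z$ is a compact curve.}\\

Let $\fg_0$ be a solution. For $\fg$ near its orbit there is a unique $\psi\in\cD$ such that $\fg-\psi^*\fg_0$ is small and divergence-free for $\psi^*\fg_0$. It depends smoothly on $\fg$, by the implicit function theorem and the smoothness of $\fg_0$. Let $\chi(\fg)$ be a cutoff function of the $H^m$ norm of this difference, measured with $\psi^*\fg_0$. For a smooth invariant tensor $\kappa$, let $\hat\kappa(\fg)$ be the $L^2$-projection of $\chi(\fg)\psi^*\kappa$ onto $\ker\beta_\fg$. Then $\hat\kappa$ is a smooth $\cD$-equivariant map from all metrics to $H^{m-1}$.

At a solution we have $L\delta^*X=\beta^*\delta\delta^*X$, so the image of $L$ contains the image of $\beta^*$. By compactness, finitely many maps $\hat\kappa_j$ span the cokernel of $L$ at every point of $\mathcal Z$. Consider the equation
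\[
F(\fg,b)=\sum_ja_j\hat\kappa_j(\fg).
\]
The right side lies in $\ker\beta_\fg$ and is of lower order. So the gauge fixing applies unchanged, and the solutions in a chart are smooth. By Sard's theorem and the local properness of Fredholm maps, for a generic small $a$ the solutions near $\mathcal Z$ with $b\leq b_1$ form a compact one-dimensional manifold. Its boundary consists of one point near each point of $\mathcal Z\cap\{b=b_1\}$.\\

\noindent
{\bf Step 2: The two ends of an arc have opposite signs.}\\

At a point of the curve, the derivative of the gauge-fixed equation is a surjective map $(h,\dot b)\mapsto L'h+\dot b\,w$, where $L'$ is a compact perturbation of a strongly elliptic operator. Let $\phi$ be a linear functional that is nonzero on the tangent line. The operator
\[
(h,\dot b)\mapsto\big(L'h+\dot b\,w,\ \phi(h,\dot b)\big)
\]
is invertible, and has a sign defined as before. Orient the curve so that $\phi$ has this sign on positive tangent vectors. The orientation does not depend on $\phi$ and varies continuously. It does not depend on the chart either, since two slices through a metric are joined by a path of slices, obtained by interpolating their reference metrics.

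At a boundary point we may take $\phi=\dot b$. So the orientation points outwards where the sign of $L$ is $+1$, and inwards where it is $-1$. This proves the claim.\\

By Proposition \ref{start}, the boundary is not empty and all its points have the same sign. This contradicts Step 2.
\end{proof}

\subsection{Proofs of Theorems A, B and C}

\begin{proof}[Proof of Theorem A]
The implication $(2)\Rightarrow(1)$ is trivial, and $(1)\Rightarrow(3)$ is the theorem of \cite{Fa} quoted in the Introduction. Assume (3). If $N|\Gamma|\leq2$, we use the de Sitter system, the Nariai system, or its quotient on $\mathbb{RP}^3$ minus a ball \cite[Section 7]{A}. Otherwise take the pair given by Proposition \ref{groups} and the solution given by Theorem \ref{exist}. It is a $\Gamma$-invariant vacuum system on $\st$ minus $N|\Gamma|$ balls, and all its surface gravities equal one. Its quotient by $\Gamma$ is the required system.
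\end{proof}

\begin{proof}[Proof of Theorem B]
The rotations fixing a vertex $p$ form a polyhedral group. The symmetry group of the simplex contains $A_5$, and the other symmetry groups contain a copy of the binary tetrahedral group. Neither of these two groups is metabelian, and neither has a subgroup of index two. So $(G,p)$ is of type (I), and Theorem \ref{exist} applies.
\end{proof}

\begin{proof}[Proof of Theorem C]
For the systems in the proof of Theorem A, $g+V^2dt^2$ is a smooth positive Einstein metric on $(M\times\so)\cup(\partial M\times D^2)=\partial(M\times D^2)$. This manifold is orientable, has fundamental group $\Gamma$, and has Euler characteristic $2N$. For $N=1$ it is therefore a rational homology sphere, and it is an integral one when $\Gamma$ is perfect.
\end{proof}

\appendix

\section{Linear rigidity of the Schwarzschild metric}

Results of the following kind are well known; see \cite{Mc} for the axisymmetric case. We include a short proof, obtained by linearizing Robinson's identity \cite{Ro}.

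\begin{prop}\label{schw}
Let $h$ be an $O(2)\times G_p$-invariant tensor on the Riemannian Schwarzschild manifold, with $\nabla^jh=O(r^{-1/2-j})$ for all $j$. If $\Ric'(h)+\beta^*\delta h=0$, then $h=0$.
\end{prop}

\begin{proof}
Applying $\beta$ and integrating by parts, we find that $\delta h$ is a decaying Killing field. So $\delta h=0$ and $\Ric'(h)=0$. Then $\tr h$ is harmonic, and it vanishes.

Let $m$ be the mass. Put $q=16m^2-V^2$, $w=|\nabla V|^2$ and $f=w/q^4$. Every static vacuum metric with $\Lambda=0$ satisfies
\[
\diver_g\Big(\frac{q^2}{V}\nabla f\Big)=\frac{2}{q^2V}\Big|\hess_gV+\frac{2V}{q}\big(3\,dV\otimes dV-wg\big)\Big|^2.
\]
On Schwarzschild, $f$ is constant and the tensor on the right vanishes. So the variation $\dot f$ in the direction $h$ solves $\diver_g(q^2V^{-1}\nabla\dot f)=0$. It vanishes on the horizon and is $O(r^{1/2})$. In the area radius $r$, its coefficients in spherical harmonics satisfy
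\[
\dot f_l''=\frac{l(l+1)}{r(r-2m)}\,\dot f_l.
\]
Thus $|\dot f_l|$ is convex, vanishes at $r=2m$ and grows sublinearly. Hence $\dot f=0$.

Adding a Lie derivative to $h$, we may suppose that $\dot V=0$ and that $h$ has no mixed components along the level spheres of $V$. Then $\dot w=0$, so $h$ is tangential. As $V$ is harmonic, the mean curvature of the level spheres does not vary. By the Codazzi equation, the variation of their traceless second fundamental form is divergence-free, and on a sphere this forces it to vanish. So $h$ is $r^2$ times a fixed tensor on $\sw$. The expansion $w=1-KV^2+o(V^2)$ shows that the Gauss curvature of the horizon does not vary, and so this tensor is a Lie derivative of the round metric.

Therefore the original tensor has the form $h=\delta^*X$, and by averaging we take $X$ invariant. The identity $\nabla^2X=\nabla h*\fg+\Rm*X$ shows that, in asymptotic coordinates, $\nabla X$ tends to a constant matrix with error $O(r^{-1/2})$. This matrix is skew and commutes with $G_p$, so it is zero. Since $\beta h=0$, we have $\nabla^*\nabla X=0$. The components of $X$ are thus $O(r^{1/2})$, with Euclidean Laplacian $O(r^{-5/2})$, so $X$ tends to a constant vector. This vector is fixed by $G_p$, so it is zero. By the maximum principle for $|X|$, we conclude that $X=0$.
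\end{proof}

\end{document}
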